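\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\JJ}{\mathfrak J}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Mod}{\operatorname{Mod}}

\title[Morita classification of Leavitt path algebras]{The converse of the Isomorphism Conjecture fails, and a single Cuntz splice decides the Morita classification of Leavitt path algebras of finite graphs}
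\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two finite graphs with isomorphic complex Leavitt path algebras are known to have isomorphic graph $C^*$-algebras. We show that the converse is false: there are two graphs with three vertices whose $C^*$-algebras are isomorphic and whose Leavitt path algebras are not Morita equivalent over any field.

The example comes with a classification theorem for all finite graphs and all fields. If the Leavitt path algebras of two finite graphs are Morita equivalent, then the graphs become flow equivalent after Cuntz splices. The role of the splices is decided by one pair of algebras, the Leavitt algebra $L_2$ and its splice $L_{2-}$. If these two are not isomorphic, Morita equivalence is exactly flow equivalence. If they are isomorphic, it is exactly flow equivalence up to Cuntz splices. In particular, the Algebraic Kirchberg--Phillips Question has a positive answer if and only if $L_2\cong L_{2-}$. We do not determine which alternative holds. The main step shows that an arbitrary Morita equivalence, with no grading, involution or diagonal to preserve, yields a Morita context of the underlying path algebras.
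\end{abstract}

\maketitle

\section{Introduction}

A finite directed graph $E$ gives rise to a shift of finite type, to a graph $C^*$-algebra $C^*(E)$ and, for each field $K$, to a Leavitt path algebra $L_K(E)$. The two algebras share so many structural properties that one may expect the same invariants to classify them. We show that this expectation is wrong over every field, and we determine the Morita classes of the algebras $L_K(E)$ up to one yes-or-no question.

\subsection{The classification questions and their state}
Hazrat's Graded Classification Conjecture \cite{Hazrat} predicted that graded $K$-theory classifies the algebras $L_K(E)$ with their $\Z$-grading. Va\v s \cite{Vas} obtained this classification for graphs with disjoint cycles, together with the conclusion that the graded algebra and the graded $C^*$-algebra of such a graph determine each other. Bilich and Dor-On \cite{BD} then showed that graded Morita equivalence for finite graphs without sinks and sources is strong shift equivalence, so the conjecture fails in general. Their proof takes place in the degree zero component and uses the grading throughout.

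Without the grading, much less is known. The Isomorphism Conjecture of Abrams and Tomforde \cite{AT} asserts that $L_{\mathbb C}(E)\cong L_{\mathbb C}(F)$ implies $C^*(E)\cong C^*(F)$. Eilers, Restorff, Ruiz and S\o rensen \cite{ERRS2} proved it for graphs with finitely many vertices. They also showed that stable isomorphism of the $C^*$-algebras is generated by the moves of flow equivalence and two more moves, the Cuntz splice and the Pulelehua move. The moves of flow equivalence preserve the Morita class of $L_K(E)$ by \cite{ALPS}. The converse of the Isomorphism Conjecture therefore depends on the other two moves. The closest published negative result we know of is due to Johansen and S\o rensen \cite{JS}. It concerns $*$-isomorphisms and integer coefficients.

The Algebraic Kirchberg--Phillips Question, posed in \cite{AALP}, asks whether $K_0$ with the class of the unit classifies the purely infinite simple algebras $L_K(E)$. Its smallest instance is the pair $L_2$, $L_{2-}$, where $L_2$ is the algebra of the graph with one vertex and two loops and $L_{2-}$ is the algebra of its Cuntz splice. For $C^*$-algebras, an argument of Cuntz, presented in \cite{Rordam}, reduces the general question to this instance. The algebraic version of that argument in \cite{ALPS} assumes an isomorphism $L_2\cong L_{2-}$ with additional properties.

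\subsection{Path contexts}
Our starting point is that the ring $L_K(E)$ distinguishes edges from ghost edges. By the module theory of Ara and Brustenga \cite{AB}, each finitely presented simple left module is finitely generated over the path algebra $KE$. On the other hand, suitable simple modules map onto the left ideals $KEv$ by linear maps which are module maps up to finite rank. Both facts pass through a Morita equivalence. Together they give the \emph{Boundedness Lemma} (Lemma \ref{lemma_bounded}), which compares the path algebras on the two sides. This use of finite rank errors is suggested by the theory of ends of groups and by Efimov's neighborhood of infinity \cite{Efimov}, although we use no result from either.

The outcome is the \emph{Context Theorem} (Theorem \ref{theorem_context}). It produces a Morita context between $KE$ and $KF$ whose trace ideals contain all long paths. We call this a \emph{path context}. It is an ungraded counterpart of the module shift equivalences of \cite{ART}. Counting dimensions in a path context gives an equivalence of the matrices $1-A_E$ and $1-A_F$, which meets the hypotheses of Boyle's theorem \cite{Boyle} except for one sign on each component that is not a cycle. The \emph{Extension Lemma} (Lemma \ref{lemma_extension}) transports a path context to any larger graph. Thus a negative sign, if it occurs once, can be produced wherever a Cuntz splice is allowed.

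\subsection{The main result and its corollaries}
For finite graphs $E$ and $F$ and a field $K$, consider the following conditions. The terms are defined in section \ref{subsection_graphs}.
\begin{enumerate}
\item The graphs $E$ and $F$ are flow equivalent.
\item The rings $L_K(E)$ and $L_K(F)$ are Morita equivalent.
\item The graph $E$ is flow equivalent to a graph obtained from $F$ by Cuntz splices, at most one in each component.
\end{enumerate}
Theorem \ref{theorem_main} states that $(1)\Rightarrow(2)\Rightarrow(3)$, that $(2)\Leftrightarrow(1)$ if $L_2\ncong L_{2-}$ over $K$, and that $(2)\Leftrightarrow(3)$ if $L_2\cong L_{2-}$ over $K$.

Two consequences hold in both alternatives. By Corollary \ref{corollary_converse}, the converse of the Isomorphism Conjecture is false. The graphs in that corollary come from \cite{ERRS1}, where they show that the Pulelehua move is needed. By Corollary \ref{corollary_disjoint}, conditions (1) and (2) are equivalent for graphs with disjoint cycles. Finally, Corollary \ref{corollary_KP} shows that any isomorphism $L_2\cong L_{2-}$ answers the Algebraic Kirchberg--Phillips Question positively, and that the determinant completes the invariant otherwise.

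We leave open whether $L_2\cong L_{2-}$. By Theorem \ref{theorem_main}, nothing else is missing from the Morita classification of Leavitt path algebras of finite graphs.

\section{Prerequisites}

Throughout, $K$ is a field and all graphs are finite. We write $1$ for identity matrices.

\subsection{Graphs and flow equivalence}\label{subsection_graphs}
We use the notation of \cite{AAS}. The adjacency matrix $A_E$ has the number of edges from $v$ to $w$ as its $(v,w)$ entry, and $v\geq w$ means that there is a path from $v$ to $w$. A \emph{component} of $E$ is a maximal strongly connected subgraph with at least one edge. It is \emph{cyclic} if it is a single cycle. The relation $\geq$ makes the set of components a poset $\PP_E$. A vertex is \emph{terminal} if it emits exactly one edge and this edge is a loop.

As in \cite{ERRS1}, we deal with sinks by plugging them. The graph $\ol E$ is obtained by adding a loop, called a \emph{plug}, at each sink of $E$. We say that $E$ and $F$ are \emph{flow equivalent} if there is a flow equivalence of the two-sided edge shifts of $\ol E$ and $\ol F$ which carries the orbits of the plugs onto the orbits of the plugs. For graphs without sinks, this is the usual notion.

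If $w$ is a vertex of a noncyclic component, the \emph{Cuntz splice} $E_w$ is obtained by adding two vertices $v_1$ and $v_2$, one edge from $v_i$ to $v_j$ for all $i,j\in\{1,2\}$, one edge from $w$ to $v_1$, and one edge from $v_1$ to $w$.

A graph is \emph{reduced} if each vertex is on a cycle and each cyclic component is a loop. In a graph without sinks, one can delete a vertex $v$ which has no loop and replace each path of length two with middle vertex $v$ by an edge. This is a flow equivalence. Repeating it turns any graph without sinks into a reduced graph. The process does not change the noncyclic components, so it commutes with Cuntz splices.

\subsection{Equivalences of matrices}\label{subsection_equivalences}
Let $\PP$ be a finite poset. Fix a countable index set divided into infinite blocks labeled by $\PP$. A \emph{$\PP$-matrix} is an integer matrix on this set which differs from the identity in finitely many entries and whose $(i,j)$ block is zero unless $i\geq j$. The $i$-th diagonal block of a $\PP$-matrix $U$ is denoted by $U_i$. If $E$ is reduced and $\PP_E$ is identified with $\PP$, we place the vertices of the component $E_i$ in the block $i$ and extend $1-A_E$ by the identity to a $\PP$-matrix. If $E_i$ is cyclic, both cokernels of $(1-A_E)_i$, on rows and on columns, are infinite cyclic groups generated by the class of the vertex of $E_i$.

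Let $E$ and $F$ be reduced, with $\PP_E=\PP_F=\PP$ and with the same cyclic labels. An \emph{equivalence} $E\to F$ is a pair of $\PP$-matrices $(U,W)$ with $U(1-A_E)W=1-A_F$ such that
\begin{itemize}
\item $\det U_i=1$ and $\det W_i=\pm1$ for all $i$, and
\item if $i$ is cyclic, then $\det W_i=1$ and the maps which $U_i$ and $W_i$ induce on the two cokernels take the class of the vertex of $E_i$ to the class of the vertex of $F_i$.
\end{itemize}
We call $\det W_i$ the \emph{sign} at $i$. Equivalences can be composed, and their signs multiply.

\begin{theorem}\cite[Theorems 3.1 and 3.3]{Boyle}\label{theorem_Boyle}
If there is an equivalence $E\to F$ with all signs equal to $1$, then there is a flow equivalence of the edge shifts of $E$ and $F$ which takes $E_i$ to $F_i$ for each $i$.
\end{theorem}

\begin{lemma}\label{lemma_splice}
If $E$ is reduced and $w$ is in a noncyclic component $E_i$, there is an equivalence $E\to E_w$ with sign $-1$ at $i$ and sign $1$ elsewhere.
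\end{lemma}
\begin{proof}
The block of $1-A_{E_w}$ on $v_1,v_2$ is $s=\left(\begin{smallmatrix}0&-1\\-1&0\end{smallmatrix}\right)$. The $(1,1)$ entry of $s^{-1}=s$ is zero. Hence, elementary operations on the rows and columns $w,v_1,v_2$ turn $1-A_{E_w}$ into $(1-A_E)\oplus s$. It remains to note that $\det s=-1$.
\end{proof}

We also use Franks' theorem \cite{Franks}: strongly connected graphs $E$ and $F$ which have edges and are not cycles are flow equivalent if and only if $1-A_E$ and $1-A_F$ have isomorphic cokernels and equal determinants. The graphs of $L_2$ and $L_{2-}$ have determinants $-1$ and $1$.

\subsection{Path algebras and Leavitt path algebras}
The algebra $L=L_K(E)$ is generated by orthogonal idempotents $v\in E^0$ and elements $e,e^*$ for $e\in E^1$, subject to $s(e)e=er(e)=e$, $r(e)e^*=e^*s(e)=e^*$, $e^*d=\delta_{e,d}r(e)$, and $v=\sum_{s(e)=v}ee^*$ if $v$ is not a sink. It is $\Z$-graded and has a $K$-linear involution $*$. It contains the path algebra $\A=KE$, and $L=\A\A^*$. Let $J$ be the ideal of $\A$ generated by the edges. We use the following standard facts.
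\begin{enumerate}[\upshape(F1)]
\item Each submodule of a free right $\A$-module is a direct sum of modules isomorphic to $v\A$, $v\in E^0$, and similarly on the left \cite{Green}.
\item If $x\in\A v$ and $y\in v\A$ are nonzero, then $xy\neq0$, as one sees from the terms of greatest length.
\item Each finitely generated projective right $L$-module is a direct sum of modules isomorphic to $vL$. The vertices in the ideal generated by $H\subseteq E^0$ form the hereditary and saturated closure of $H$ \cite{AMP}. If $E$ is reduced, these are the vertices $w$ with $v\geq w$ for some $v\in H$.
\item For graphs without sinks, a flow equivalence gives a Morita equivalence of the Leavitt path algebras which matches the ideals generated by corresponding components. Indeed, after sources are removed, a flow equivalence decomposes into splittings, expansions and their inverses \cite{PS}, and each of these operations gives such a Morita equivalence \cite[Sections 1 and 3]{ALPS}.
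\end{enumerate}

A right $\A$-module is \emph{torsion} if each of its elements is annihilated by a power of $J$. The next lemma is known (see \cite{AB}). We include its short proof.

\begin{lemma}\label{lemma_localization}
Let $E$ have no sinks. The functor $-\otimes_{\A}L$ is exact, its kernel consists of the torsion modules, and its right adjoint is fully faithful. If $Y$ is an $\A$-submodule of a right $L$-module, then $Y\otimes_{\A}L\cong YL$. Moreover, $J^kL=L$ for all $k$, and each $x\in L$ satisfies $xJ^k\subseteq\A$ for large $k$.
\end{lemma}
\begin{proof}
We have $1=\sum_{|p|=k}pp^*$. So $L$ is the increasing union of the projective left $\A$-modules $L^{(k)}=\bigoplus_{|p|=k}\A p^*$. This gives exactness and the last sentence. For a right $\A$-module $X$, we have $X\otimes_{\A}L^{(k)}=\bigoplus_{|p|=k}Xr(p)$, and $x\otimes1$ corresponds to $(xp)_p$. Thus $X\otimes_{\A}L=0$ exactly when $X$ is torsion. If $X$ is an $L$-module, the multiplication map $X\otimes_{\A}L^{(k)}\to X$ has inverse $x\mapsto(xp)_p$. Hence $X\otimes_{\A}L\cong X$, so restriction of scalars is fully faithful. The claim on $Y$ follows by exactness.
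\end{proof}

\subsection{Morita equivalences}
Morita equivalent rings $L=L_K(E)$ and $L'=L_K(F)$ are also Morita equivalent as $K$-algebras. To see this, recall that their centers are finite products of copies of $K$ and $K[x,x^{-1}]$ \cite{Center}. The induced isomorphism of the centers matches the factors and restricts to an automorphism $\sigma$ of the largest subfield $K$ of each. Applying $\sigma$ to coefficients defines a ring automorphism of $L'$, which preserves each direct factor of $L'$ because that factor is generated by vertices, by (F3). Twisting each factor by its automorphism makes the equivalence $K$-linear. From now on, all equivalences are $K$-linear.

We describe an equivalence by its linking algebra
\[\LL=\begin{pmatrix}L&P\\Q&L'\end{pmatrix},\qquad PQ=L,\quad QP=L',\]
and we write $1_E$ and $1_F$ for the identities of $L$ and $L'$. We let $\A'=KF$ and let $J'$ be its ideal generated by the edges.

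\section{From Morita equivalences to path contexts}

\subsection{Components, terminal loops and sinks}
For $v,w\in E^0\cup F^0$, write $v\succeq w$ if $w\in\LL v\LL$. Call $v$ and $w$ \emph{equivalent} if $v\succeq w\succeq v$. If the graphs are reduced, $\succeq$ restricts to $\geq$ on each of them by (F3).

\begin{lemma}\label{lemma_components}
Let $E$ and $F$ be reduced. If $v\in F^0$ and $vQ\cong\bigoplus_jw_jL$ with $w_j\in E^0$, then some $w_j$ is equivalent to $v$. Consequently, equivalence of vertices identifies $\PP_E$ with $\PP_F$. It matches the terminal vertices of $E$ with those of $F$.
\end{lemma}
\begin{proof}
Write $w_jP\cong\bigoplus_lv_{jl}L'$ with $v_{jl}\in F^0$. Then $v\succeq w_j\succeq v_{jl}$, and $v$ is in the ideal generated by the vertices $v_{jl}$. By (F3), $v_{jl}\geq v$ for some $j$ and $l$, so $w_j$ is equivalent to $v$. By symmetry, each equivalence class consists of the vertices of one component of $E$ and one component of $F$.

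If $v$ is terminal and $z\in E^0$ is equivalent to $v$, then $zLz$ is Morita equivalent to $vL'v\cong K[x,x^{-1}]$, so it is directly finite. A cycle $c$ at $z$ with an exit would satisfy $c^*c=z\neq cc^*$. Hence $z$ is terminal.
\end{proof}

\begin{lemma}\label{lemma_terminal}
Let $E$ and $F$ be any graphs. After twisting the equivalence by an automorphism of $L'$ which fixes the vertices, the following holds. If $z\in E^0$ and $w\in F^0$ are equivalent terminal vertices with loops $c$ and $c'$, there are $u\in zPw$ and $u'\in wQz$ such that $uu'=z$, $u'u=w$ and $cu=uc'$.
\end{lemma}
\begin{proof}
The bimodule $z\LL w$ is invertible over the rings $z\LL z=K[c,c^*]$ and $w\LL w=K[c',c'^*]$. These are commutative principal ideal domains, so it is free of rank one. Thus $z\LL\cong w\LL$, which gives $u$ and $u'$. Conjugation by them is a $K$-isomorphism of Laurent polynomial algebras, so $u'cu$ is $\lambda c'$ or $\lambda c'^*$ for some $\lambda\in K^\times$. As $c'$ has no exit, $L'$ has an automorphism which takes $c'$ to $u'cu$ and fixes the vertices and all other edges. We twist by the product of these automorphisms over all pairs $(z,w)$. Distinct terminal vertices of one graph are not equivalent, so the pairs are disjoint.
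\end{proof}

\begin{lemma}\label{lemma_sinks}
The algebras $L_K(E)$ and $L_K(F)$ are Morita equivalent if and only if there is a Morita equivalence of $L_K(\ol E)$ and $L_K(\ol F)$ which matches the vertices of the plugs of $\ol E$ with those of $\ol F$.
\end{lemma}
\begin{proof}
The modules $zL$, for the sinks $z$ of $E$, represent the isomorphism classes of simple projective right $L$-modules \cite[Section 2.6]{AAS}. An $L_K(\ol E)$-module is the same as an $L$-module $X$ together with a linear automorphism of $Xz=\operatorname{Hom}_L(zL,X)$ for each sink $z$. So an equivalence $\Mod L\to\Mod L'$ lifts to an equivalence for the plugged graphs which matches the functors $X\mapsto Xz$, and hence the plugs.

For the converse, apply Lemma \ref{lemma_terminal} to $\ol E$ and $\ol F$. The ideals generated by the elements $c-s(c)$, for the plugs $c$, then correspond to each other. The quotients by them are $L_K(E)$ and $L_K(F)$.
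\end{proof}

\subsection{Finitely presented simple modules}
The following lemma is contained in the results of \cite{AB}.

\begin{lemma}\label{lemma_simple}
If $E$ has no sinks, each finitely presented simple left $L$-module is finitely generated over $\A$.
\end{lemma}
\begin{proof}
Using $*$, it is enough to show that a finitely presented simple right module $X$ is finitely generated over $\A^*$. Since $xL=xJ^kL$ for $x\in L^r$, we can take the relations of $X$ in $\A^r$. So $X=Y\otimes_{\A}L$, where $Y$ is the quotient of $\A^r$ by finitely many elements $g_j\in\A^rv_j$.

Order the paths of $\A^r$ by length and then lexicographically. After finitely many reductions, no leading path of a $g_j$ is a prefix of the leading path of another. The paths which have none of these leading paths as a prefix then form a basis of $Y$. Those basis paths which are at least as long as all the leading paths span a submodule $Y_0$ of finite codimension, and $Y_0$ is a direct sum of modules $v\A$.

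Suppose that $Y_0\neq0$. By Lemma \ref{lemma_localization}, some $vL$ embeds in $X$. The vertex $v$ connects to the base $w$ of a cycle $c$, so $wL$ embeds in $X$ and is simple. For $0\neq y\in wL$, the element $(w-c)y$ has at least two nonzero homogeneous components because $c^*c=w$. Thus $0\neq(w-c)L\neq wL$, a contradiction. Hence $Y$ is finite-dimensional, and $X=(Y\otimes1)\A\A^*=(Y\otimes1)\A^*$.
\end{proof}

A linear map $\theta$ of left modules over an algebra is an \emph{almost homomorphism} if $\xi\mapsto\theta(a\xi)-a\theta(\xi)$ has finite rank for each $a$ in the algebra. It is enough to check this on algebra generators.

\begin{lemma}\label{lemma_almost}
Let $F$ be reduced and let $w\in F^0$ be nonterminal. There is a finitely presented simple left $L'$-module $X$ and an almost homomorphism $\theta:X\to L'$ with image $\A'w$.
\end{lemma}
\begin{proof}
Let $c$ be a cycle based at $w$. It has an exit $d$. Let $q$ be the proper prefix of $c$ ending at $s(d)$, and let $\eta$ be an eventually periodic infinite path starting at $r(d)$. The paths $c^nqd\eta$, $n\geq0$, are distinct and tail equivalent. A tail equivalence class contains finitely many periodic paths, so one of these paths, say $\omega$, is not periodic.

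Let $X$ be the Chen module with basis the tail equivalence class of $\omega$. An edge acts by being prefixed and a ghost edge by removing a prefix. This module is simple \cite{Chen}, and it is finitely presented because $\omega$ is eventually periodic \cite[Theorem 2.8]{AMT}. Since $\omega$ is not periodic, the paths $p\omega$ with $r(p)=w$ are distinct. Put $\theta(p\omega)=p$ and let $\theta$ vanish on the other basis paths. Then $\theta$ commutes with the vertices. For an edge $e$ and a basis path $\xi$, we have $\theta(e\xi)=e\theta(\xi)$ unless $e\xi=\omega$, and $\theta(e^*\xi)=e^*\theta(\xi)$ unless $\xi=\omega$.
\end{proof}

\begin{lemma}\label{lemma_bounded} {\bf The Boundedness Lemma.}
Let $E$ and $F$ be reduced and let the equivalence be twisted as in Lemma \ref{lemma_terminal}. For each finite-dimensional $V\subseteq P$, there is a finite-dimensional $V_1\subseteq P$ such that
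\[V\A'\subseteq\A V_1.\]
The same holds with the roles of $E$ and $F$ interchanged.
\end{lemma}
\begin{proof}
It is enough to treat $V\A'w$ for each $w\in F^0$.

Let $w$ be nonterminal and let $X$ and $\theta$ be as in Lemma \ref{lemma_almost}. The $L$-module $\wt X=P\otimes_{L'}X$ is simple and finitely presented. By Lemma \ref{lemma_simple}, $\wt X=\A Z$ for a finite-dimensional $Z$. An element $y\in Q$ maps $\wt X$ to $X$ by $y(x\otimes\xi)=(yx)\xi$. Choose $x_i\in P$ and $y_i\in Q$ with $\sum_ix_iy_i=1_E$ and define
\[\wt\theta:\wt X\to P,\qquad\wt\theta(\zeta)=\sum_ix_i\theta(y_i\zeta).\]
Let $\equiv$ denote equality up to a finite rank map of the variable $\zeta$ or $\xi$. For $a\in L$ and $x\in P$,
\begin{align*}
\wt\theta(a\zeta)&=\sum_{i,j}x_i\theta\big((y_iax_j)y_j\zeta\big)\equiv\sum_{i,j}x_iy_iax_j\theta(y_j\zeta)=a\wt\theta(\zeta),\\
\wt\theta(x\otimes\xi)&=\sum_ix_i\theta\big((y_ix)\xi\big)\equiv x\theta(\xi).
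\end{align*}
Let $V_1$ be spanned by $\wt\theta(Z)$ and by the images of these finite rank errors, for $a\in E^0\cup E^1$ and for $x$ in a basis of $V$. By induction on the length of a path $p$, we have $\wt\theta(pZ)\subseteq\A V_1$. So $\wt\theta(\wt X)\subseteq\A V_1$, and
\[V\A'w=V\theta(X)\subseteq\wt\theta(\wt X)+V_1\subseteq\A V_1.\]

Now let $w$ be terminal, and let $z,c,c',u$ be as in Lemmas \ref{lemma_components} and \ref{lemma_terminal}. We have $\A'w=(Kw+\sum_d\A'd)K[c']$, where $d$ runs over the edges other than $c'$ which end at $w$. Their sources are nonterminal. By the first case, $V\A'w\subseteq\A V_2K[c']$ for a finite-dimensional $V_2\subseteq Pw$. The module $Pw=Lu$ is the increasing union of the modules $\A c^{*n}u$, so one of them contains $V_2$. Each of them is closed under right multiplication by $c'$, since $c^{*n}uc'=c\,c^{*n}u$. Thus $V\A'w\subseteq\A c^{*n}u$ for some $n$.

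The hypotheses are symmetric in $E$ and $F$, which gives the last sentence.
\end{proof}

\subsection{Path contexts}
\begin{definition}
Let $E$ and $F$ have no sinks. A \emph{path context} between them is a Morita context algebra $\Gamma=\left(\begin{smallmatrix}\A&M\\N&\A'\end{smallmatrix}\right)$ with the following properties.
\begin{enumerate}[\upshape(C1)]
\item The bimodules $M$ and $N$ are finitely generated and projective on both sides.
\item The products $M\otimes_{\A'}N\to\A$ and $N\otimes_{\A}M\to\A'$ are injective.
\item The ideals $I=MN$ and $I'=NM$ satisfy $J^k\subseteq I\subseteq J$ and $J'^k\subseteq I'\subseteq J'$ for some $k$.
\end{enumerate}
If $E$ and $F$ are reduced and $\PP_E=\PP_F$, the context is \emph{triangular} if $v\Gamma w\neq0$, for vertices $v$ in the block $i$ and $w$ in the block $j$, implies $i\geq j$.
\end{definition}

\begin{theorem}\label{theorem_context} {\bf The Context Theorem.}
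Let $E$ and $F$ be reduced graphs with Morita equivalent Leavitt path algebras, and identify $\PP_E$ with $\PP_F$ by Lemma \ref{lemma_components}. Then there is a triangular path context between $E$ and $F$.
\end{theorem}
\begin{proof}
Twist the equivalence as in Lemma \ref{lemma_terminal}. We find the context inside $\LL$.

{\bf The right module structures.} Write $1_F=\sum_{j=1}^ry_jx_j$ with $x_j\in P$ and $y_j\in Q$. Let $V$ and $Y$ be the spans of the $x_j$ and the $y_j$, so that $YL=Q$. Take $V_1$ from the Boundedness Lemma. For all large $m$, we have $V_1YJ^m\subseteq\A$. Put $N=\A'YJ^m$. This is an $\A'$-$\A$-bimodule with
\[NL=Q\qquad\text{and}\qquad VN\subseteq\A V_1YJ^m\subseteq\A.\]
The map $n\mapsto(x_jn)_j$ embeds $N$ in $\A^r$, so $N$ is a direct sum of modules $v\A$ by (F1). The sum is finite because $N\otimes_{\A}L\cong Q$ is finitely generated. We define $M\subseteq P$ symmetrically.

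{\bf Condition (C3).} The subspace $MN$ of $L$ is a finitely generated right $\A$-module, so $MNJ^l\subseteq J$ for large $l$. Likewise, $NMJ'^l\subseteq J'$. Replace $N$ by $NJ^l$ and $M$ by $MJ'^l$, which amounts to increasing $m$. Then $I\subseteq J$ and $I'\subseteq J'$. Also, $IL=MQ=PQ=L$. Write $1_E=\sum a_jb_j$ with $a_j\in I$ and $b_j\in L$. If $b_jJ^k\subseteq\A$ for all $j$, then $J^k\subseteq I$. The same argument applies to $I'$.

{\bf Condition (C2).} The right $\A$-module $M\otimes_{\A'}N$ is projective. So it embeds in
\[M\otimes_{\A'}N\otimes_{\A}L\cong M\otimes_{\A'}L'\otimes_{L'}Q\cong P\otimes_{L'}Q\cong L,\]
and this embedding is the product map. The other product is treated symmetrically.

{\bf The left module structures.} If $n_1,\ldots,n_s$ generate $N$ as a right module, then $x\mapsto(xn_j)_j$ embeds $M$ in the left module $\A^s$, because $NL=Q$. So $M$ is a direct sum of modules $\A v$. The sum is finite because $JM$ contains $IM=MI'$, which has finite codimension in $M$. The same holds for $N$, and (C1) follows.

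{\bf Triangularity.} Let $0\neq x\in vMv'$ for $v\in E^0$ and $v'\in F^0$. By (F2), $x\A'\cong v'\A'$. As $N$ is left flat, (C2) shows that $xn\neq0$ for each nonzero $n\in v'N$. Write $v'N\cong\bigoplus_jw_j\A$. Then $v'Q\cong\bigoplus_jw_jL$, so some $w_j$ is equivalent to $v'$ by Lemma \ref{lemma_components}. For $0\neq n\in v'Nw_j$, we get $0\neq xn\in v\A w_j$. Thus $v\geq w_j$, and $w_j$ is in the block of $v'$. The argument for $N$ is symmetric.
\end{proof}

\section{The signs of a path context}

\subsection{The matrices of a path context}
For a finite-dimensional bimodule $X$, let $[X]$ be the matrix with entries $\dim_KvXw$. Given a path context, put $a=1-A_E$, $b=1-A_F$, and
\begin{align*}
R&=[M/MJ'],&\Lambda&=[M/JM],&C&=[\A/I],\\
R'&=[N/NJ],&\Lambda'&=[N/J'N],&C'&=[\A'/I'].
\end{align*}
Thus $vM\cong\bigoplus_{v'}(v'\A')^{R(v,v')}$ and $Mv'\cong\bigoplus_v(\A v)^{\Lambda(v,v')}$, and similarly for $N$. As $vMN\supseteq vJ^k\neq0$, no row of $R$ is zero. If $E$ is reduced, then $MNv\supseteq J^kv\neq0$, so no column of $\Lambda'$ is zero.

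\begin{lemma}\label{lemma_matrices}
The following relations hold, as do those obtained by interchanging $E$ and $F$:
\begin{equation}\label{equation_relations}
aR=\Lambda b,\qquad RR'+Ca=1,\qquad\Lambda\Lambda'+aC=1,\qquad C\Lambda=RC'.
\end{equation}
Consequently, the matrices
\[U=\begin{pmatrix}1&0\\\Lambda'&1\end{pmatrix}\begin{pmatrix}1&-\Lambda\\0&1\end{pmatrix},\qquad W=\begin{pmatrix}C&R\\-\Lambda'&b\end{pmatrix},\]
indexed by $E^0\sqcup F^0$, are invertible over $\Z$ and satisfy $U(a\oplus1)W=1\oplus b$.
\end{lemma}
\begin{proof}
For finite-dimensional $X$, we have $[M\otimes_{\A'}X]=R[X]$ and $[X\otimes_{\A}M]=[X]\Lambda$. The same rules hold for $N$, and for $J$ with $A_E$ in place of both matrices. Now
\[JM/JMJ'\cong J\otimes_{\A}(M/MJ'),\qquad MJ'/JMJ'\cong(M/JM)\otimes_{\A'}J'.\]
Computing $[M/JMJ']$ in two ways gives $\Lambda+A_ER=R+\Lambda A_F$, which is the first relation. Next, $I/IJ\cong M\otimes_{\A'}(N/NJ)$ by (C2), and $J/IJ\cong(\A/I)\otimes_{\A}J$. Computing $[\A/IJ]$ in two ways gives $C+RR'=1+CA_E$. Similarly, $[\A/JI]=C+\Lambda\Lambda'=1+A_EC$. The last relation expresses $M/IM=M/MI'$.

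By these relations,
\[W\begin{pmatrix}a&-\Lambda\\R'&C'\end{pmatrix}=1\qquad\text{and}\qquad(a\oplus1)W=\begin{pmatrix}1-\Lambda\Lambda'&\Lambda b\\-\Lambda'&b\end{pmatrix}.\]
Multiplying the last matrix by $U$ gives $1\oplus b$.
\end{proof}

We call $\varepsilon=\det W=\pm1$ the \emph{sign} of the context. It satisfies $\det b=\varepsilon\det a$, and it is defined even when these determinants vanish.

\begin{proposition}\label{proposition_triangular}
For a triangular path context between reduced graphs $E$ and $F$, the following hold.
\begin{enumerate}[\upshape(1)]
\item The context restricts to a path context between $E_i$ and $F_i$ for each $i$. Its matrices are the $i$-th diagonal blocks of the matrices above.
\item The component $E_i$ is cyclic if and only if $F_i$ is. In this case, $R_i=R'_i=\Lambda_i=\Lambda'_i=1$.
\item The pair $(U,W)$ is an equivalence $E\to F$. Its sign at $i$ is the sign of the context between $E_i$ and $F_i$.
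\end{enumerate}
\end{proposition}
\begin{proof}
Let $1_i$ be the sum of the vertices of $E_i$ and $F_i$. The algebra $1_i\Gamma1_i$ is a Morita context between $KE_i$ and $KF_i$, with bimodules $M_i=1_iM1_i$ and $N_i=1_iN1_i$. By triangularity, $1_iM$ is a direct sum of modules $v'\A'$ with $v'$ in blocks $j\leq i$. For $j<i$, we have $v'\A'1_i=0$ and $v'N1_i=0$. Hence $M_i$ is the projective right $KF_i$-module given by $R_i$, and $M_i\otimes_{KF_i}N_i\cong1_iM\otimes_{\A'}N1_i\cong1_iI1_i$. The other module structures and the other product are treated in the same way. This proves (1).

If $E_i$ is a loop, then $a_i=0$, so $R_iR'_i=1$ by \eqref{equation_relations}. Here $R_i$ is a row and $R'_i$ is a column with positive entries. So $M_i\cong v'KF_i$ for a vertex $v'$. On the other hand, $M_i$ is a finitely generated left module over $KE_i\cong K[x]$. The quotients $M_i/I_i^nM_i=M_i/M_iI_i'^n$ therefore have dimensions linear in $n$. By (C3), they map onto the span of the paths of length less than $n$ from $v'$. In a noncyclic component, the number of such paths grows exponentially. So $F_i$ is a loop, and the converse follows by symmetry. The relations $R_iR'_i=\Lambda_i\Lambda'_i=1$ among nonnegative integers now give (2).

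By triangularity, $U$ and $W$ are $\PP$-matrices, and $\det U_i=1$. For cyclic $i$,
\[U_i=\begin{pmatrix}1&-1\\1&0\end{pmatrix},\qquad W_i=\begin{pmatrix}C_i&1\\-1&0\end{pmatrix},\qquad U_i\begin{pmatrix}0&0\\0&1\end{pmatrix}W_i=\begin{pmatrix}1&0\\0&0\end{pmatrix}.\]
Thus $\det W_i=1$. The first column of $U_i$ and the first row of $W_i$ have second entry $1$, which is the condition on the cokernels. This proves (3).
\end{proof}

\subsection{Extending a path context}
\begin{lemma}\label{lemma_extension} {\bf The Extension Lemma.}
Let $\Gamma$ be a path context between $E$ and $F$ with sign $\varepsilon$. Let $G$ be a finite set of new vertices and let $\wt E$ and $\wt F$ be the graphs with
\[A_{\wt E}=\begin{pmatrix}A_E&X\\Y&Z\end{pmatrix},\qquad A_{\wt F}=\begin{pmatrix}A_F&\Lambda'X\\YR&Z+YCX\end{pmatrix},\]
where $X$, $Y$ and $Z$ are nonnegative integer matrices such that $\wt E$ has no sinks. Then there is a Morita equivalence of $L_K(\wt E)$ and $L_K(\wt F)$ which takes $gL_K(\wt E)$ to $gL_K(\wt F)$ for each $g\in G$. Moreover, $\det(1-A_{\wt F})=\varepsilon\det(1-A_{\wt E})$.
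\end{lemma}
\begin{proof}
The graph $\wt F$ has no sinks because $R$ has no zero row. Let $T$ be the span of $G$, and let $\X$, $\Y$ and $\ZZ$ be the spans of the edges counted by $X$, $Y$ and $Z$. Unlabeled tensor products are taken over the span of the relevant vertices. Let $\wt\Gamma$ be obtained from $\Gamma\times T$ by freely adjoining these edges $d$, subject to $s(d)d=dr(d)=d$. Cutting a word at its new vertices gives
\begin{equation}\label{equation_words}
\wt\Gamma=\Gamma\;\oplus\;(T\oplus\Gamma1_E\otimes\X)\otimes\Phi\otimes(T\oplus\Y\otimes1_E\Gamma),
\end{equation}
where $\Phi$ is the tensor algebra over $T$ of $\ZZ\oplus\Y\otimes\A\otimes\X$. Put $p=1_E+1_T$ and $q=1_F+1_T$.

{\bf The two corners.} By \eqref{equation_words}, $p\wt\Gamma p=K\wt E$. By (C1), we can write
\[N\otimes\X=\A'\otimes\X',\qquad\Y\otimes M=\Y'\otimes\A',\]
where $[\X']=\Lambda'X$ and $[\Y']=YR$. Write $\A=D\oplus I$ as bimodules over the vertices, so that $[D]=C$, and put $\ZZ'=\ZZ\oplus\Y\otimes D\otimes\X$. By (C2), $\Y\otimes I\otimes\X=\Y'\otimes\A'\otimes\X'$. Hence $\Phi$ is also the tensor algebra of $\ZZ'\oplus\Y'\otimes\A'\otimes\X'$, and \eqref{equation_words} gives
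\[q\wt\Gamma q=\A'\;\oplus\;(T\oplus\A'\otimes\X')\otimes\Phi\otimes(T\oplus\Y'\otimes\A').\]
This is the path algebra $K\wt F$, with bases of $\X'$, $\Y'$ and $\ZZ'$ as the new edges.

{\bf The equivalence.} By (C3), there is a homomorphism from $\wt\Gamma$ onto the span of all vertices which annihilates $J$, $J'$, $M$, $N$ and the new edges. Let $\JJ$ be its kernel. Then $p\JJ p$ and $q\JJ q$ are the ideals generated by the edges in the two corners. The quotients of $\wt\Gamma$ by $\wt\Gamma p\wt\Gamma$ and $\wt\Gamma q\wt\Gamma$ are $\A'/I'$ and $\A/I$. So both of these ideals contain $\JJ^m$ for some $m$. Also,
\[\wt\Gamma p=p\wt\Gamma p+N\,p\wt\Gamma p,\qquad\wt\Gamma q=q\wt\Gamma q+(M+D\X)\,q\wt\Gamma q,\]
where the second equality uses $I\X=M(N\X)$. Thus $\wt\Gamma p$ and $\wt\Gamma q$ are finitely generated right modules over the respective corners.

Consider the functor $\Mod\wt\Gamma\to\Mod L_K(\wt E)$ given by $H\mapsto Hp\otimes_{K\wt E}L_K(\wt E)$. It is exact and has a fully faithful right adjoint, since this is true of $H\mapsto Hp$ and of the functor in Lemma \ref{lemma_localization}. By \cite[III.2, Proposition 5]{Gabriel}, it identifies $\Mod L_K(\wt E)$ with the quotient of $\Mod\wt\Gamma$ by its kernel. The kernel consists of the modules $H$ such that $Hp$ is torsion.

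We claim that $Hp$ is torsion if and only if each element of $H$ is annihilated by a power of $\JJ$. One implication is clear. Suppose that $Hp$ is torsion and let $h\in H$. The finitely generated module $h\wt\Gamma p$ is annihilated by some $(p\JJ p)^n$. Since
\[\JJ^{(m+1)n+m}\subseteq(\wt\Gamma p\wt\Gamma\JJ)^n\,\wt\Gamma p\wt\Gamma=\wt\Gamma(p\JJ p)^n\wt\Gamma,\]
this power of $\JJ$ annihilates $h$, and the claim follows.

The same argument applies to $q$. So $\Mod L_K(\wt E)$ and $\Mod L_K(\wt F)$ are equivalent to the same quotient category. For $g\in G$, the module $g\wt\Gamma$ has images $gL_K(\wt E)$ and $gL_K(\wt F)$.

{\bf The determinant.} With the indices ordered as $E^0,F^0,G$, Lemma \ref{lemma_matrices} gives
\begin{equation}\label{equation_extended}
(U\oplus1)\begin{pmatrix}a&0&-X\\0&1&0\\-Y&0&1-Z\end{pmatrix}(W\oplus1)=\begin{pmatrix}1&0&-X\\0&b&-\Lambda'X\\-YC&-YR&1-Z\end{pmatrix}.
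\end{equation}
Clearing the blocks $-X$ and $-YC$ by elementary operations turns the right side into $1\oplus(1-A_{\wt F})$.
\end{proof}

\subsection{The two algebras $L_2$ and $L_{2-}$}
\begin{proposition}\label{proposition_negative}
If there is a path context of sign $-1$ between strongly connected graphs which are not cycles, then $L_2\cong L_{2-}$.
\end{proposition}
\begin{proof}
Let the graphs be $E$ and $F$ and let $n=|E^0|$. Apply the Extension Lemma with $G$ a copy of $E^0$ and $X=Y=Z=1$. Then
\[\det(1-A_{\wt E})=\det\begin{pmatrix}a&-1\\-1&0\end{pmatrix}=(-1)^n,\qquad\det(1-A_{\wt F})=-(-1)^n.\]
The graph $\wt E$ is strongly connected. So is $\wt F$, because $R$ has no zero row and $\Lambda'$ has no zero column. Neither is a cycle. By Franks' theorem, one of them is flow equivalent to the graph of $L_2$ and the other to the graph of $L_{2-}$. By (F4) and the Extension Lemma, $L_2$ and $L_{2-}$ are Morita equivalent. Each nonzero finitely generated projective $L_2$-module is isomorphic to $L_2$, by (F3) and since $L_2\cong L_2\oplus L_2$. Hence $L_{2-}\cong L_2$.
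\end{proof}

\begin{proposition}\label{proposition_splice}
Suppose that $L_2\cong L_{2-}$. If $H$ is a reduced graph and $w$ is in a noncyclic component $H_i$, there is a Morita equivalence of $L_K(H)$ and $L_K(H_w)$ which matches the corresponding components.
\end{proposition}
\begin{proof}
Let $E$ be the subgraph of $H_w$ on $v_1$ and $v_2$, and let $F$ be the graph of $L_{2-}$. The graph $E$ is an out-split of the graph of $L_2$. So the Context Theorem gives a path context between $E$ and $F$. Its sign is $-1$ because $\det a=-1$ and $\det b=1$.

Apply the Extension Lemma with $G=H^0$ and $\wt E=H_w$. The matrices $X$ and $Y$ count only the two edges between $w$ and $v_1$. So $\wt F$ consists of $H$, of $F$, of at least one edge in each direction between $w$ and $F$, and of additional loops at $w$. It is reduced and has the same poset of components as $H$, with $F$ contained in the component $i$. The Morita equivalence of $L_K(H_w)$ and $L_K(\wt F)$ matches the components, since each of them meets $H^0$.

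The matrices $U$ and $W$ in \eqref{equation_extended}, and the elementary operations which follow it, involve only indices of the block $i$. They form an equivalence $H_w\to\wt F$ with sign $-1$ at $i$ and sign $1$ elsewhere. Its composition with the equivalence $H\to H_w$ of Lemma \ref{lemma_splice} has all signs equal to $1$. By Theorem \ref{theorem_Boyle} and (F4), there is a Morita equivalence of $L_K(H)$ and $L_K(\wt F)$ which matches the components.
\end{proof}

\section{The main result and its corollaries}

\subsection{The classification theorem}
\begin{theorem}\label{theorem_main}
Let $K$ be any field and let $E$ and $F$ be finite graphs. Consider the following conditions.
\begin{enumerate}[\upshape(1)]
\item The graphs $E$ and $F$ are flow equivalent.
\item The rings $L_K(E)$ and $L_K(F)$ are Morita equivalent.
\item The graph $E$ is flow equivalent to a graph obtained from $F$ by Cuntz splices, at most one in each component.
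\end{enumerate}
Then $(1)\Rightarrow(2)\Rightarrow(3)$. If $L_2\ncong L_{2-}$ over $K$, then $(2)\Leftrightarrow(1)$. If $L_2\cong L_{2-}$ over $K$, then $(2)\Leftrightarrow(3)$.
\end{theorem}
\begin{proof}
By Lemma \ref{lemma_sinks} and (F4), we may replace $E$ and $F$ by the reduced forms of $\ol E$ and $\ol F$, provided that all flow equivalences and Morita equivalences are required to match the plugs. Each step below preserves the correspondence of components, and hence this requirement.

The implication $(1)\Rightarrow(2)$ is (F4).

Assume (2). The Context Theorem and Proposition \ref{proposition_triangular} give an equivalence $E\to F$. Let $S$ be the set of components at which its sign is $-1$. These components are noncyclic. Let $F_S$ be obtained from $F$ by one Cuntz splice in each of them. By Lemma \ref{lemma_splice}, there is an equivalence $E\to F_S$ with all signs equal to $1$. So (3) holds by Theorem \ref{theorem_Boyle}. If $i\in S$, the context between $E_i$ and $F_i$ has sign $-1$, and $L_2\cong L_{2-}$ by Proposition \ref{proposition_negative}. Thus, if $L_2\ncong L_{2-}$, then $S$ is empty and (1) holds.

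If $L_2\cong L_{2-}$, then $(3)\Rightarrow(2)$ by (F4) and Proposition \ref{proposition_splice}.
\end{proof}

A graph with disjoint cycles has only cyclic components, so it admits no Cuntz splice. This gives an ungraded companion of the classification in \cite{Vas} for finite graphs.

\begin{corollary}\label{corollary_disjoint}
Let $E$ and $F$ be finite graphs with disjoint cycles. Over any field, $L_K(E)$ and $L_K(F)$ are Morita equivalent if and only if $E$ and $F$ are flow equivalent.
\end{corollary}

\subsection{Graph $C^*$-algebras and the converse of the Isomorphism Conjecture}
For an integer $n\geq0$, let $E(n)$ be the graph with adjacency matrix
\[\begin{pmatrix}1&1&n\\0&2&1\\0&0&1\end{pmatrix}.\]

\begin{corollary}\label{corollary_converse} {\bf The converse of the Isomorphism Conjecture is false.}
The $C^*$-algebras $C^*(E(0))$ and $C^*(E(2))$ are isomorphic. For every field $K$, the rings $L_K(E(0))$ and $L_K(E(2))$ are not Morita equivalent.
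\end{corollary}
\begin{proof}
The two $C^*$-algebras are stably isomorphic by \cite{ERRS1} (see also \cite[Section 1.2]{ERRS2}). Call the vertices $u,w,z$. The group $K_0(C^*(E(n)))$ is generated by their classes, subject to $[w]+n[z]=0$ and $[w]+[z]=0$. For $n\in\{0,2\}$, it is infinite cyclic with generator $[1]=[u]$. Its positive cone is generated by the classes of the vertices, so it consists of the nonnegative multiples of $[1]$. Hence a stable isomorphism preserves $[1]$. Full projections in a stabilized graph $C^*$-algebra are equivalent if they have the same $K_0$-class \cite[Section 7]{AMP}. So $C^*(E(0))\cong C^*(E(2))$.

Suppose that $L_K(E(n))$ and $L_K(E(m))$ are Morita equivalent. Both graphs are reduced and their components form a chain. By the Context Theorem, Lemma \ref{lemma_matrices} and Proposition \ref{proposition_triangular}, there are upper triangular matrices $R$ and $\Lambda$, with first and last diagonal entries equal to $1$, such that
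\[\begin{pmatrix}0&1&n\\0&1&1\\0&0&0\end{pmatrix}R=\Lambda\begin{pmatrix}0&1&m\\0&1&1\\0&0&0\end{pmatrix}.\]
Multiply both sides on the left by $(1,-1,0)$ and write $(1,-1,0)\Lambda=(1,t,t')$. The result is $(0,0,n-1)=(0,1+t,m+t)$. Thus $t=-1$ and $n=m$.
\end{proof}

\begin{remark}
The Pulelehua move changes the Morita class of $L_K(E(0))$ over every field. By \cite[Section 1.2]{ERRS2}, this move turns $E(0)$ into a graph which is flow equivalent to the splice $E(2)_w$. Suppose that $L_K(E(0))$ and $L_K(E(2)_w)$ were Morita equivalent. If $L_2\cong L_{2-}$, Theorem \ref{theorem_main} would contradict Corollary \ref{corollary_converse}. Otherwise, it would make $E(0)$ and $E(2)_w$ flow equivalent, although their middle components have determinants $-1$ and $1$.
\end{remark}

\subsection{The Algebraic Kirchberg--Phillips Question}
\begin{corollary}\label{corollary_KP}
Consider the purely infinite simple Leavitt path algebras $L_K(E)$ of finite graphs over a field $K$.
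\begin{enumerate}[\upshape(1)]
\item If $L_2\cong L_{2-}$, the pair $(K_0(L_K(E)),[1])$ is a complete isomorphism invariant.
\item If $L_2\ncong L_{2-}$, the triple $(K_0(L_K(E)),[1],\det(1-A_E))$ is a complete isomorphism invariant.
\end{enumerate}
\end{corollary}
\begin{proof}
The reduced form of such a graph is strongly connected and is not a cycle. The group $K_0(L_K(E))$ is isomorphic to the cokernel of $1-A_E$, so it determines $\det(1-A_E)$ up to sign. A Cuntz splice keeps the cokernel and changes the sign of the determinant. By Franks' theorem and Theorem \ref{theorem_main}, the Morita classes are therefore classified by $K_0$ in case (1), and by $K_0$ and the determinant in case (2). Finally, two Morita equivalent algebras of this class are isomorphic whenever their pairs $(K_0,[1])$ are isomorphic \cite[Section 2]{ALPS}.
\end{proof}

\end{document}
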